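\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\xx}{\langle x\rangle}
\newcommand{\us}{u^{\mathrm{sol}}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title{Global dispersive decay of localized solutions for the KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ifrim, Koch and Tataru showed that KdV solutions with localized data of size $\epsilon\ll1$ obey the linear dispersive bounds up to time $\epsilon^{-3}$. We prove that, once an explicit soliton component is subtracted, the same bounds hold for all times and for data of any size. In particular, they hold globally for the solution itself if and only if the Lax operator has no negative eigenvalues. We also obtain soliton resolution in $L^\infty$, with possibly infinitely many solitons.
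\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is concerned with the pointwise decay of real valued solutions to the Korteweg--de Vries equation (KdV) on the line,
\begin{equation}\label{kdv}
u_t+u_{xxx}-6uu_x=0,\qquad u(0)=u_0 .
\end{equation}
For localized data, the evolution eventually departs from the linear one in two ways. Solitons may separate to the right, and a dispersive shock may form near the origin. Our aim is to find out how much of the linear decay survives these two effects.

Throughout, solutions are those of Killip and Visan \cite{KV}, who proved that the flow extends from Schwartz data to a jointly continuous map $\R\times H^{-1}\to H^{-1}$. By symmetry we only consider $t>0$.

\subsection{Decay on the quartic time scale}
Set $\xx=(x^2+t^{2/3})^{1/2}$. Linear waves with localized data of size $\epsilon$ satisfy the Airy type bounds
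\begin{equation}\label{airy}
|v|\lesssim \epsilon t^{-\frac14}\xx^{-\frac14},\qquad |v_x|\lesssim \epsilon t^{-\frac34}\xx^{\frac14},
\end{equation}
which improve on the elliptic side to
\begin{equation}\label{ell}
\xx|v|+t^{\frac12}\xx^{\frac12}|v_x|\lesssim \epsilon\ln(2+t^{-\frac13}\xx),\qquad x\ge0 .
\end{equation}
The main theorem of Ifrim, Koch and Tataru \cite{IKT} states that if
\begin{equation}\label{ikt}
\|u_0\|_{\dot B^{-1/2}_{2,\infty}}+\|xu_0\|_{\dot H^{1/2}}\le\epsilon\ll1,
\end{equation}
then the solution of \eqref{kdv} satisfies \eqref{airy} and \eqref{ell} for $t\ll\epsilon^{-3}$. They also explain that both solitons and dispersive shocks can appear at this time. This leads to the following problem.

\medskip
\textbf{Question:} \emph{Are solitons the only obstruction to \eqref{airy} and \eqref{ell} at later times?}
\medskip

We show that the answer is yes. A statement valid for all times can be rescaled to any value of $\epsilon$, so this is necessarily a large data result.

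\subsection{Solitons and radiation}
The spectrum of the Lax operator $L(t)=-\partial_x^2+u(t)$ is conserved. We denote its negative eigenvalues by $-\kappa_1^2<-\kappa_2^2<\cdots$, and the real $L^2$ normalized eigenfunctions by $\phi_j(t,x)$. If there are none, we set $\kappa_1=0$. Guided by the trace formula of Deift and Trubowitz \cite{DT}, we split
\begin{equation}\label{split}
u=\us+v,\qquad \us=-4\sum_j\kappa_j\phi_j^2 .
\end{equation}
For a pure multisoliton one has $v=0$. We call $v$ the radiation.

For a fixed, sufficiently decaying datum, inverse scattering gives detailed asymptotics in various regions. See Ablowitz and Segur \cite{AS} for the overall picture, Eckhaus and Schuur \cite{ES} for the emergence of solitons, and Deift, Venakides and Zhou \cite{DVZ} for the collisionless shock region. Grunert and Teschl \cite{GT} treat the regions $|x|\gtrsim t$ for data with finitely many moments; see also \cite{Gi} for the soliton region and \cite{LW} for Dirac data. Rybkin \cite{Ry} showed that the Deift--Trubowitz formula persists along the flow when $(1+|x|)u_0\in L^1$.

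In all of these works there are finitely many solitons. By contrast, \eqref{ikt} allows small multiples of $x/(1+x^2)$, which are not integrable and have infinitely many eigenvalues. We are not aware of earlier bounds of the form \eqref{airy}, \eqref{ell} which hold for all $(t,x)$ with constants controlled by a norm of the data. For the Benjamin--Ono equation, soliton resolution was recently proved in \cite{GGM}, and infinite multisolitons were studied in \cite{GG}.

\subsection{The main results}
We measure the data in the norm
\[
\|f\|_Y=\sup_{\lambda\in2^{\mathbb Z}}\Big(\lambda^{-\frac12}\|P_\lambda f\|_{L^2}+\lambda^{\frac12}\|xP_\lambda f\|_{L^2}\Big),\qquad f\in H^{-1},
\]
where $P_\lambda$ are the Littlewood--Paley projectors. This amounts to relaxing $\dot H^{1/2}$ to $\dot B^{1/2}_{2,\infty}$ in \eqref{ikt}.

\begin{theorem}\label{t:main}
Let $\epsilon>0$ be arbitrary, and assume that $\|u_0\|_Y\le\epsilon$.

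a) For all $t>0$ the radiation $v$ satisfies \eqref{airy} and \eqref{ell}, as well as
\begin{equation}\label{unif}
|v(t,x)|\lesssim \epsilon^{\frac12}t^{-\frac12}\ln^{\frac12}(2+\epsilon^3t).
\end{equation}

b) The solution $u$ satisfies the same three bounds outside the region
\begin{equation}\label{solreg}
(\epsilon t)^{\frac12}<x/8<\kappa_1^2t .
\end{equation}
In particular it satisfies them for all $x$ when $t\le\epsilon\kappa_1^{-4}$, and globally when $L(0)\ge0$.

c) The logarithm in \eqref{unif} may be omitted if, in addition, $u_0$ is a finite measure with
\begin{equation}\label{extra}
\textstyle\int|u_0|+\|xu_0\|_{L^\infty}\le\epsilon .
\end{equation}
All implicit constants are universal.
\end{theorem}

Bounds for derivatives are understood almost everywhere. One always has $\kappa_1\lesssim\epsilon$, so part (b) contains the theorem of \cite{IKT}, which we do not use. By \eqref{unif}, after the quartic time the radiation decays faster than the linear rate $t^{-1/3}$.

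The name given to $\us$ is justified by our second result.

\begin{theorem}\label{t:res}
Let $\|u_0\|_Y<\infty$. Then there are $x_j(t)=4\kappa_j^2t+O_{j,u_0}(\ln^2t)$ so that
\[
\lim_{t\to\infty}\Big\|u(t,x)+\sum_j2\kappa_j^2\sech^2\big(\kappa_j(x-x_j(t))\big)\Big\|_{L^\infty_x}=0 .
\]
\end{theorem}

In the last section we check that the time $\epsilon\kappa_1^{-4}$ is optimal up to logarithms, and that the rate $t^{-1/2}$ in part (c) is optimal. We do not know whether the logarithm in \eqref{unif} is needed in the absence of \eqref{extra}.

The main difficulty is that at frequencies $k\ll\epsilon$ the transmission coefficient can be exponentially small in $\epsilon/k$, so the problem is far from perturbative. We therefore work with the argument of the diagonal Green's function, which is always bounded. This is essentially the xi function of Gesztesy and Simon \cite{GS}. We show that it has small averages away from the stationary frequency.

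The comparison used for this purpose is inspired by the work of Breimesser and Pearson \cite{BP} and Remling \cite{Re} on reflectionless limits of translates of a potential; see \cite{Ko} for an extension to the KdV flow. Here a quantitative version is needed, and the monotonicity which is available for translations needs a substitute. Propositions~\ref{p:phase} and \ref{p:cancel} provide these. We also use a local sum rule in the spirit of Deift and Killip \cite{DK,Ki}.

Section~\ref{s:lin} contains the linear spectral analysis. In Section~\ref{s:global} we reduce Theorem~\ref{t:main} to four propositions, which are proved in Sections~\ref{s:phase}--\ref{s:point}. Theorem~\ref{t:res} is proved in Section~\ref{s:res}.

\subsection{Notations}
We set $\Lambda(s)=\ln(2+s)$, except under the assumption \eqref{extra}, when we set $\Lambda=1$. For $k>0$ let
\[
A(k)=1+\frac\epsilon k\Lambda\Big(\frac\epsilon k\Big),\qquad m(k)=\min\Big\{1,\frac\epsilon k\Big\}.
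\]
Both functions are nonincreasing, and
\begin{equation}\label{A}
k\,m(k)A(k)\approx\epsilon\Lambda(\epsilon/k),\qquad sA(s)\lesssim kA(k)\ln(2k/s)\quad\text{for }s\le k .
\end{equation}
Given $(t,x)$ we write $D(k)=|x|+12tk^2$. The letter $c$ denotes small universal constants, and $C,K$ large ones. In each proof $K$ is chosen last. For $\varphi$ supported in an interval of radius $r$ we let $\|\varphi\|_n=\sum_{j\le n}r^j\|\varphi^{(j)}\|_{L^\infty}$.

Unless stated otherwise, $u_0$ is a Schwartz function, and so is $u(t)$. This qualitative assumption is removed at the end of Section~\ref{s:global}.

\section{Linear spectral analysis}\label{s:lin}

\subsection{Jost solutions and the trace formula}
We recall some classical facts; see \cite{DT,GT}. The Lax system
\begin{equation}\label{lax}
-\psi_{xx}+u\psi=k^2\psi,\qquad \psi_t=(2u+4k^2)\psi_x-u_x\psi
\end{equation}
has a two dimensional space of solutions, parametrized by $(\psi,\psi_x)$ at any one point. Wronskians are independent of $(t,x)$. The Jost solutions $\psi_\pm\sim e^{\pm i(kx+4k^3t)}$, $x\to\pm\infty$, are analytic in $\Im k>0$ and smooth up to the real line. The same asymptotics, also differentiated in $x$, hold as $|k|\to\infty$. Moreover
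\[
W:=\psi_+\psi_{-,x}-\psi_{+,x}\psi_-=-2ik/T,
\]
and for real $k\ne0$ we have
\begin{equation}\label{scat}
T\psi_\mp=\overline{\psi_\pm}+R_\pm\psi_\pm,\qquad |R_\pm|^2+|T|^2=1 .
\end{equation}
The coefficient $R=R_+$ is rapidly decreasing. The Weyl functions $w_\pm=\psi_{\pm,x}/\psi_\pm$ solve $w_x=u-k^2-w^2$, and $\pm\Im w_\pm>0$ for $0\le\arg k<\pi/2$.

By a \emph{boundary functional} at $(t,x)$ we mean $\ell\psi=a\psi(t,x)+b\psi_x(t,x)$ with $(a,b)\in\R^2\setminus\{0\}$. The zeros of $\ell\psi_\pm$ in $\Im k>0$ are simple and purely imaginary. They correspond to the eigenvalues of $L(t)$ on a half-line with the boundary condition $\ell\psi=0$. We set
\[
g_\ell=\frac{\ell\psi_+\,\ell\psi_-}{W},\qquad G_\ell=-2ikg_\ell,\qquad M_\ell(\tau)=|G_\ell(\tau e^{i\pi/4})|,
\]
and drop the index when $\ell\psi=\psi(t,x)$. Then $g=(w_--w_+)^{-1}$ is the diagonal Green's function. Each $g_\ell$ is a Herglotz function of $k^2$. Its measure is supported in $\spec L$ and has mass $(\ell\phi_j)^2$ at $-\kappa_j^2$. Thus $G_\ell$ has residue $i(\ell\phi_j)^2$ at $i\kappa_j$. For $k>0$, \eqref{scat} gives
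\begin{equation}\label{real}
G_\ell=|\ell\psi_+|^2+R(\ell\psi_+)^2,\qquad |\arg G_\ell|\le\arcsin|R|,\qquad \frac{|T|}2\le\Big|\frac{\ell\psi_+}{\ell\psi_-}\Big|\le\frac2{|T|}.
\end{equation}
Finally, $G=1+u/(2k^2)+O(|k|^{-3})$ at infinity. Integrating $k(G-1)$ around a large half-disc yields the Deift--Trubowitz formula
\begin{equation}\label{trace}
v=-\frac4\pi\int_0^\infty k\Im G\,dk .
\end{equation}
By \eqref{real} it may be differentiated in $x$.

\subsection{Three lemmas on analytic functions}

\begin{lemma}\label{l:herg}
Let $\tau>0$, $|z|\approx\tau$, $\Im z>0$, and fix $\chi\in C_c^\infty(\R)$. Then
\[
|G_\ell(z)|\lesssim\frac{\tau^2M_\ell(\tau)}{\dist(z^2,\spec L)},\qquad
\sum_{\kappa_j\le\tau}(\ell\phi_j)^2\lesssim\tau M_\ell(\tau),\qquad
\Big|\int_0^\infty\chi\Big(\frac k\tau\Big)kG_\ell\,dk\Big|\lesssim\tau^2M_\ell(\tau).
\]
\end{lemma}

\begin{proof}
Rescale to $\tau=1$. In the variable $\lambda=k^2$ we have the Nevanlinna representation
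\[
g_\ell=a+b\lambda+\int\Big(\lambda+\frac{1+\lambda^2}{s-\lambda}\Big)d\omega(s),\qquad |a|+b+\omega(\R)\approx M_\ell(1),
\]
with $b,\omega\ge0$. The first two bounds follow. In the third, $g_\ell$ is integrated against the compactly supported H\"older function $\chi(\sqrt{\lambda_+})\sqrt{\lambda_+}$, and such functions have bounded Cauchy transforms.
\end{proof}

In the next two lemmas $I=[k_1-r,k_1+r]$.

\begin{lemma}\label{l:stokes}
Let $F(k+i\eta)$ be analytic for $k\in I$, $0<\eta\le r$, continuous up to $\eta=0$, and bounded by $(r/\eta)^n$. Then $|\int\varphi F\,dk|\lesssim_n r\|\varphi\|_{n+1}$ for $\varphi\in C_c^\infty(I)$.
\end{lemma}

\begin{proof}
The extension $\tilde\varphi=\sum_{j\le n}\varphi^{(j)}(k)(i\eta)^j/j!$ satisfies $2\bar\partial\tilde\varphi=\varphi^{(n+1)}(i\eta)^n/n!$. Apply Stokes' theorem to $\tilde\varphi F$ in $I\times[0,r]$.
\end{proof}

\begin{lemma}\label{l:exp}
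Let $r\le k_1/10$ and $\delta\lesssim1$. Assume that
\begin{equation}\label{small}
\Big|\int\varphi\arg G_\ell\,dk\Big|\lesssim r\delta\|\varphi\|_5\qquad\text{for all }\varphi\in C_c^\infty(I).
\end{equation}
Then for $\varphi$ supported in the middle half of $I$ we have
\[
\Big|\int\varphi\Im G_\ell\,dk\Big|\lesssim r\delta\,|G_\ell(k_1+ir)|\,\|\varphi\|_8 .
\]
\end{lemma}

\begin{proof}
It suffices to consider $h=G_\ell/2k$, which has positive real part in the first quadrant. Translate and rescale so that $I=[-1,1]$ and $|h(i)|=1$. Take a cutoff $\chi\in C_c^\infty(I)$ equal to $1$ on $[-\frac34,\frac34]$, and set
\[
F(z)=\frac1\pi\int\frac{\chi\arg h}{k-z}\,dk,\qquad H=\log h-F .
\]
By \eqref{small}, $|F|\lesssim\delta\eta^{-6}$ for $\eta=\Im z\le1$. The function $\Im H$ is bounded and vanishes on $[-\frac34,\frac34]$. By reflection, $|H-H(i)|\lesssim1$ for $|\Re z|\le\frac12$, $0\le\eta\le1$. Hence $|e^H|\approx1$ in this rectangle.

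Where $\delta\eta^{-6}\le1$ we obtain $|h-e^H|=|e^H||e^F-1|\lesssim\delta\eta^{-6}$. Elsewhere we use the bound $|h|\lesssim\eta^{-1}$, given by the Schwarz lemma. In both cases $|h-e^H|\lesssim\delta\eta^{-7}$. Since $e^H$ is real on the real axis, Lemma~\ref{l:stokes} concludes the proof.
\end{proof}

\subsection{Bounds at the initial time}
In this subsection $t=0$. By Bernstein's inequality and interpolation, $u_\lambda=P_\lambda u_0$ satisfies
\begin{equation}\label{dyadic}
\|u_\lambda\|_{L^1}+\lambda^{-\frac12}\|u_\lambda\|_{L^2}+\lambda^{\frac12}\|xu_\lambda\|_{L^2}+\lambda^{-1}\|u_\lambda\|_{L^\infty}+\|xu_\lambda\|_{L^\infty}\lesssim\epsilon .
\end{equation}
So do $\lambda^{-1}\partial_xu_\lambda$ and $\lambda\partial_x^{-1}u_\lambda$.

\begin{lemma}\label{l:direct}
a) For $0\le\arg k\le\pi/4$, $\tau=|k|$ and $\tau|y|\ge1$ we have
\[
|w_\pm(0,y,k)\mp ik|\lesssim\tau\, m(\tau)e^{CA(\tau)}.
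\]

b) For $k>0$ we have $|R(k)|\lesssim m(k)$ and $|T(k)|\ge e^{-CA(k)}$.

c) We have $\kappa_1\lesssim\epsilon$ and $\#\{j:\kappa_j\ge\tau\}\lesssim A(\tau)$. For any boundary functional, at any time, $\ell\psi_\pm$ has $O(A(\tau))$ zeros in $i[\tau,\infty)$.
\end{lemma}

\begin{proof}
Given $\tau>0$, we decompose $u_0=f_1+f_2+U'$ so that
\[
\|f_1'\|_{L^1}\le\tfrac1{10}\tau^2m(\tau),\qquad
\|f_2\|_{L^1}+\tau\|U\|_{L^1}+\|U\|_{L^2}^2\lesssim\epsilon\Lambda(\epsilon/\tau),\qquad
\|xU\|_{L^\infty}\lesssim m(\tau).
\]
Under \eqref{extra} we take $f_2=u_0$. Otherwise we cut at the frequencies $c\tau^2/(\tau+\epsilon)$ and $\tau+\epsilon$, and sum \eqref{dyadic}.

Let $p=k(1-f_1/k^2)^{1/2}$ and $\zeta=ip+U$. Then $\Im\zeta\approx\tau$, and
\[
\zeta'-(u_0-k^2-\zeta^2)=ip'-f_2+2ipU+U^2 .
\]
Since $\Im k^2\ge0$, the backward Riccati flow maps the upper half-plane holomorphically into itself. Hence it does not increase the hyperbolic distance $d_h$. Both $w_+$ and $\zeta$ tend to $ik$ at $+\infty$, so at every point
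\[
d_h(w_+,\zeta)\le\int\frac{|ip'-f_2+2ipU+U^2|}{\Im\zeta}\,dx\lesssim A(\tau)-1 .
\]
The same holds for $w_-$ and $-ip+U$ in the lower half-plane. Part (a) follows from $|w_+-\zeta|\le(e^{d_h}-1)\Im\zeta$. For real $k$ we obtain $d_h(w_+,\overline{w_-})\lesssim A-1$. This gives (b), because
\[
|R|=\Big|\frac{w_+-\overline{w_-}}{w_+-w_-}\Big|=\tanh\tfrac12d_h(w_+,\overline{w_-}).
\]

For (c) we use $|\int U'f^2|\le\frac12\|f'\|_{L^2}^2+2\|Uf\|_{L^2}^2$ to get
\[
L+\tau^2\ge\tfrac12(-\partial_x^2+\tau^2)-|f_2|-2U^2 .
\]
The number of $\kappa_j\ge\tau$ is at most the trace of the associated Birman--Schwinger operator, which is $O(A(\tau)-1)$. In particular it is zero if $\tau\ge C\epsilon$. By the min-max principle, a half-line operator has at most one more eigenvalue in $(-\infty,-\tau^2]$ than $L(t)$.
\end{proof}

Far from the origin the data reflects little, in an averaged sense. We state this on the right half-line; the left one is symmetric.

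\begin{lemma}\label{l:tail}
Let $\tau>0$ and $\tau y_0\ge KA(\tau)$.

a) We have $\psi_+(0,y_0,k)\ne0$ for $\Im k\ge\tau/2$.

b) There is $y\in[y_0,2y_0]$ so that $s_+=\dfrac{ik-w_+(0,y,k)}{ik+w_+(0,y,k)}$ satisfies
\[
\|s_+\|_{L^2(\tau/2,2\tau)}\lesssim\epsilon\tau^{-\frac32}y_0^{-1}.
\]
\end{lemma}

\begin{proof}
Split $u_0=u_\lo+u_\hi$ at frequency $\tau$, and set $q=\tau^{-2}|u_\lo'|+\tau^{-1}|u_\hi|$. By \eqref{dyadic}, respectively \eqref{extra}, we have $|xu_\lo|\lesssim\epsilon\Lambda(\tau|x|)$. Since $\Lambda(A(\tau))\lesssim\Lambda(\epsilon/\tau)$, this and \eqref{dyadic} give
\[
\|u_\lo\|_{L^\infty(y_0,\infty)}\lesssim K^{-\frac12}\tau^2,\qquad
\|q\|_{L^2(y_0,\infty)}\lesssim\epsilon\tau^{-\frac32}y_0^{-1}\lesssim K^{-1}\tau^{\frac12}.
\]
By the Gagliardo--Nirenberg inequality, $L+\tau^2/4$ is then positive definite on $H^1_0(y_0,\infty)$. This proves (a).

Summing \eqref{dyadic} also gives $\|u_\lo\|_{L^2(y_0,2y_0)}\lesssim\epsilon y_0^{-1/2}$. Thus we can choose $y$ with $|u_\lo(y)|\lesssim\epsilon/y_0$. For $x\ge y$, $\Re k\in[\tau/4,4\tau]$ and $\eta=\Im k\in[0,\tau/4]$, let
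\[
p=k(1-u_\lo/k^2)^{\frac12},\qquad s=\frac{ip-w_+}{ip+w_+}.
\]
Then $\Re p\approx\tau$ and $\Im p\approx\eta$. Also $|s|\lesssim1$, since $\Im w_+>0$. The Riccati equation becomes
\[
s'=-2ips+\frac{p'}{2p}(1-s^2)+\frac{iu_\hi}{2p}(1+s)^2=-2ips+O(q),\qquad s(+\infty)=0 .
\]
By Young's inequality, $\|s\|_{L^2}\lesssim\eta^{-1}\|q\|_{L^2}$, with norms taken over $(y,\infty)$. Therefore the analytic function
\[
F(k)=\int_y^\infty\frac{p'-iu_\hi}{p}\,s\,dx
\]
satisfies $|F|\lesssim\eta^{-1}\|q\|_{L^2}^2$. For real $k$, the equation for $s$ gives
\[
\partial_x\ln(1-|s|^2)=-\Re\Big(\frac{p'-iu_\hi}{p}\,s\Big),
\qquad\text{hence}\qquad |s(y)|^2\le-\ln(1-|s(y)|^2)=-\Re F .
\]
Lemma~\ref{l:stokes} now yields $\int_{\tau/2}^{2\tau}|s(y)|^2dk\lesssim\|q\|_{L^2}^2$. It remains to note that $|s(y)-s_+|\lesssim\tau^{-2}|u_\lo(y)|\lesssim\epsilon\tau^{-2}y_0^{-1}$.
\end{proof}

\section{The nonlinear global result}\label{s:global}

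Here we state the four steps in the proof of Theorem~\ref{t:main}, and then combine them. We fix $(t,x)$ and a boundary functional $\ell$ at that point. No constant depends on these choices.

\medskip
\textbf{I. Bounds for the nonlinear phase.} We connect $(t,x)$ to an initial point $(0,y)$ by means of
\[
E(k)=\frac{\ell\psi_+}{\ell\psi_-}\cdot\frac{\psi_-(0,y)}{\psi_+(0,y)},\qquad \theta(k)=2k(x-y)+8k^3t .
\]
Let $i\nu_j$ list the zeros of the four factors of $E$ in the upper half-plane, and let
\[
B(z)=\sum_j\ln_+\frac{|z|}{2|z-i\nu_j|}.
\]
Note that $B=0$ for $0\le\arg z\le\pi/3$. The first step compares $E$ with $e^{i\theta}$.

\begin{proposition}\label{p:phase}
For $\Im z\ge0$, $\tau=|z|>0$ and $0<\alpha\le1$ we have
\[
\big|\ln|E(z)|+\Im\theta(z)\big|\lesssim A(\tau)+B(z)+\Im z\,\Big(\alpha^2(|x-y|+t\tau^2)+\frac{A(\tau)}\tau\ln^2\frac2\alpha\Big).
\]
\end{proposition}

\textbf{II. Cancellation away from the stationary point.} A linear wave with spectral parameter $k_1$ reaches $(t,x)$ if it starts at $x+12tk_1^2$. If that point is far from the origin, then $\arg G_\ell$ has small averages near $k_1$.

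\begin{proposition}\label{p:cancel}
Let $k_1>0$, $N=x+12tk_1^2$ and $0<r\le ck_1|N|/D(k_1)$. Then \eqref{small} holds in $I=[k_1-r,k_1+r]$ with
\[
\delta=\frac{\epsilon}{k_1^{3/2}r^{1/2}|N|}+m(k_1)\Big(\frac{A(k_1)}{|N|r}\Big)^4 .
\]
\end{proposition}

\textbf{III. Localization of the eigenfunctions.} This is the counterpart of step II for the negative spectrum.

\begin{proposition}\label{p:eig}
Let $\kappa=\kappa_j$ and $N=x-4t\kappa^2\neq0$. If $\kappa|N|\ge KA(\kappa)\ln^2(2D(\kappa)/|N|)$, then
\[
(\ell\phi_j)^2\lesssim\kappa M_\ell(\kappa)\,e^{-\kappa|N|/4}.
\]
\end{proposition}

\textbf{IV. Pointwise bounds.} The two previous steps become effective above the frequency $\sigma=\sigma(t,x)$ defined by
\[
\sigma D(\sigma)=A(\sigma).
\]
We also set
\[
\sigma_0=\min\{\sigma,\epsilon\},\qquad k_0=\Big(\frac{|x|}{12t}\Big)^{\frac12},\qquad \mu=(\sigma^2+k_0^2)^{\frac12},\qquad \Delta=\Big(\frac{A(k_0)}{24tk_0}\Big)^{\frac12}.
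\]
For $x<0$, $k_0$ is the stationary point, and $\Delta$ is the width of the window around it in which step II gives no gain. Since $\Delta^2/k_0^2=A(k_0)/(k_0D(k_0))$, we have $\Delta\le k_0$ exactly when $k_0\ge\sigma$. Let
\[
V_0=\sigma^2m(\sigma)+\frac\epsilon{D(\sigma)}\ln\frac{2\mu}\sigma,\qquad
V_1=m(k_0)k_0\Delta\,\mathbf 1_{\{x<0,\ k_0\ge\sigma\}}.
\]

\begin{proposition}\label{p:point}
We have $M(\tau)\lesssim1$ for $\tau\ge\sigma_0$, and
\begin{align}
|v|+\mu^{-1}|v_x|&\lesssim V_0+V_1,\label{vV}\\
|\us|+\mu^{-1}|\us_x|&\lesssim\sigma^2m(\sigma)+k_0^2\,\mathbf 1_{\{0<x<8\kappa_1^2t,\ k_0\ge\sigma\}}.\label{sV}
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $d=D(\sigma)=12t\mu^2$. Then
\[
1\le A(\sigma)=\sigma d\le\mu d\lesssim(t^{-\frac13}d)^{\frac32}.
\]
Hence $d\gtrsim\xx$, and both $\epsilon/\sigma$ and $\mu/\sigma$ are $O((t^{-1/3}d)^{3/2})$. By \eqref{A} we have $\sigma^2m(\sigma)\approx\epsilon\Lambda(\epsilon/\sigma)/d$. Therefore
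\[
V_0\lesssim\epsilon d^{-1}\ln(2+t^{-\frac13}d),\qquad \mu V_0\lesssim\epsilon(td)^{-\frac12}\ln(2+t^{-\frac13}d).
\]
In these two bounds we may replace $d$ by $\xx$. This gives \eqref{ell}, and is more than is needed for \eqref{airy}. If $V_1\ne0$, then $\mu\approx k_0$ and $|x|\approx d\approx\xx$, and \eqref{A} gives
\begin{equation}\label{V1}
V_1^2\approx\frac\epsilon t\,m(k_0)\Lambda(\epsilon/k_0)\lesssim\frac{\epsilon^2}{tk_0}.
\end{equation}
This completes the proof of \eqref{airy}.

For \eqref{unif} and part (c) we show that $(V_0+V_1)^2\lesssim\epsilon\Lambda(\epsilon^3t)/t$. For $V_1$ this follows from \eqref{V1}, since $k_0\gtrsim t^{-1/3}$ there. The term $\sigma^2m(\sigma)$ is largest at $x=0$. At that point $12t\sigma^3=A(\sigma)\ge1$, so by \eqref{A} its square is $O(\epsilon\Lambda(\epsilon t^{1/3})/t)$. Finally $\sigma^2d=\sigma A(\sigma)\gtrsim\epsilon$, so the second term in $V_0$ is $O(\epsilon\mu/(d\sigma))=O((\epsilon/t)^{1/2})$.

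For (b), suppose that the last term in \eqref{sV} is nonzero at a point outside \eqref{solreg}. Then $d\approx x\le8(\epsilon t)^{1/2}$, so $k_0^2\lesssim\epsilon/x\lesssim V_0$.

It remains to consider general data. Let $u_0^n=\chi(x/R_n)P_{\le n}u_0$, where $\chi$ is real, $\hat\chi\in C_c^\infty$ and $\chi(0)=1$. These are Schwartz functions, and $u_0^n\to u_0$ in $H^{-1}$ if $R_n\to\infty$ fast enough. The $Y$ norm is a scale invariant $H^1$ bound for $\hat u_0$ on dyadic annuli, and it controls $\|\hat u_0\|_{L^\infty}$. Multiplication by $\chi(x/R_n)$ mollifies the Fourier transform on the scale $R_n^{-1}$. This preserves the bound on the annuli $\lambda\gg R_n^{-1}$. On the other annuli the mollified function is $O(\epsilon)$ and its derivative is $O(\epsilon R_n)$. Hence $\|u_0^n\|_Y\lesssim\epsilon$. The bound \eqref{extra} is also preserved up to a constant.

By \cite{KV}, $u^n(t)\to u(t)$ in $H^{-1}$. Then for large $b$ the resolvents $(L^n(t)+b)^{-1}$ converge in norm from $H^{-1}$ to $H^1$. In particular the negative eigenvalues converge. If $f$ is continuous and vanishes on $[0,\infty)$, then
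\begin{equation}\label{fL}
\sum_jf(-\kappa_j^2)\phi_j(x)^2=\big\langle(L+b)^2f(L)e_x,e_x\big\rangle,\qquad e_x=(L+b)^{-1}\delta_x .
\end{equation}
The right side is continuous in $x$, and passes to the limit uniformly in $x$. Taking $f(\lambda)=\sqrt{\lambda_-}$, we see that $\us$ is well defined and that $v^n(t)\to v(t)$ in distributions. All the bounds pass to the limit.
\end{proof}

\section{Bounds for the nonlinear phase}\label{s:phase}

Here we prove Proposition~\ref{p:phase}. The function $Q=Ee^{-i\theta}$ is meromorphic in the upper half-plane, and $|Q|\to1$ at infinity. Since the Wronskian of $\psi_\pm$ and $\overline{\psi_\pm}$ has modulus $2|k|$, the four factors of $E$ do not vanish for real $k\ne0$, and vanish at most to first order at $0$. So the Poisson--Jensen formula applies:
\[
\ln|Q(z)|=\frac1\pi\int\frac{\Im z}{|z-s|^2}\ln|Q(s)|\,ds+\sum_j\pm\ln\Big|\frac{z+i\nu_j}{z-i\nu_j}\Big| .
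\]
By \eqref{real} and Lemma~\ref{l:direct},
\[
\big|\ln|Q(s)|\big|\lesssim A(|s|),\qquad \#\{j:\nu_j\ge\lambda\}\lesssim A(\lambda).
\]

For dyadic $\lambda\le\tau/4$, consider the contribution of $|s|,\nu_j\in(\lambda/2,\lambda]$. Expanding the two kernels at $s=0$ and $\nu_j=0$, we write it as
\[
b_\lambda\frac{\Im z}{\tau^2}+O\Big(\frac{\lambda^2A(\lambda)}{\tau^2}\Big),\qquad |b_\lambda|\lesssim\lambda A(\lambda),
\]
with $b_\lambda$ independent of $z$. By \eqref{A} the errors add up to $O(A(\tau))$. The remaining $s$ and $\nu_j$ contribute $O(A(\tau)+B(z))$, since $|z+i\nu|\le|z-i\nu|+2\tau$. Thus
\begin{equation}\label{Qb}
\ln|Q(z)|=b(\tau)\frac{\Im z}{\tau^2}+O(A(\tau)+B(z)),\qquad b(\tau)=\sum_{\lambda\le\tau/4}b_\lambda .
\end{equation}
The sum converges because $\ln|Q|$ is locally integrable. Using \eqref{A} again,
\begin{equation}\label{bdiff}
|b(\tau)-b(\alpha\tau)|\lesssim\tau A(\tau)\ln^2(2/\alpha).
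\end{equation}

The bounds for $b_\lambda$ are not summable as $\lambda\to0$, which reflects the slow decay of the data. We claim that nevertheless
\begin{equation}\label{b}
|b(\tau)|\lesssim\tau\,\Gamma,\qquad \Gamma:=A(\tau)+\tau|x-y|+t\tau^3 .
\end{equation}
The proposition follows from \eqref{Qb}, \eqref{bdiff} and \eqref{b} applied at $\alpha\tau$.

To prove the claim we use the solution
\[
S=\frac{\psi_+(0,y)\psi_--\psi_-(0,y)\psi_+}{W}
\]
of \eqref{lax}. Its Cauchy data at $(0,y)$ are $(0,1)$. Hence $\ell S$ is a real entire function of $k^2$, and $|\ell S|$ is symmetric with respect to both axes. With $g_0=g(0,y,k)$ we have the identities
\begin{equation}\label{S}
(\ell S)^2=g_\ell\,g_0\,\frac{(1-E)^2}{E},\qquad g_\ell(1-E)=\frac{\ell\psi_+\,\ell S}{\psi_+(0,y)}.
\end{equation}
Let $z_*=\frac\tau4e^{i\pi/4}$, and consider the subharmonic function
\[
\Psi=2\ln|\ell S|-\ln|g_\ell(z_*)g_0(z_*)| .
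\]
On the arc $|z|=\tau$, $0<\arg z<\pi/2$, Lemma~\ref{l:herg}, \eqref{Qb} and \eqref{S} give
\[
\Psi(z)\le\frac{|b(\tau)|}\tau+C\big(\Gamma+B(z)+|\ln\sin(2\arg z)|\big).
\]
The mean of $B$ over this arc is $O(A(\tau))$. The harmonic measure of the disc $|z|<\tau$ at $z_*$ is a probability measure with bounded density. Therefore
\[
\Psi(z_*)\le|b(\tau)|/\tau+C\Gamma .
\]
On the other hand, \eqref{Qb} and \eqref{bdiff} show that
\[
\big|\ln|E(z_*)|\big|\ge2\sqrt2\,|b(\tau)|/\tau-C\Gamma .
\]
If the left side is at most $1$, we are done. Otherwise \eqref{S} gives $\Psi(z_*)\ge|\ln|E(z_*)||-1$, and \eqref{b} follows because $2\sqrt2>1$. \qed

\section{Cancellation away from the stationary point}\label{s:cancel}

In this section we prove Proposition~\ref{p:cancel}. We abbreviate $A=A(k_1)$, $m=m(k_1)$ and $D=D(k_1)$. We take $N>0$. For $N<0$ one exchanges the two half-lines and replaces $E$ by $1/E$. By \eqref{real} and Lemma~\ref{l:direct}(b),
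\begin{equation}\label{trivial}
|\arg G_\ell(k)|\lesssim m(k),\qquad k>0 .
\end{equation}
Thus we may assume that $Nr\ge KA$. We choose $y\in[N/4,N/2]$ by Lemma~\ref{l:tail}(b) with $\tau=k_1$, and work in the rectangle
\[
\mathcal R=\{k+i\eta:\ |k-k_1|\le4r,\ 0\le\eta\le4r\}.
\]

\medskip
\textbf{A. The comparison function.} Since $tk_1r\le cN$, in $\mathcal R$ we have
\[
\Im\theta=2\eta(x-y+12tk^2-4t\eta^2)\ge\tfrac34N\eta .
\]
We apply Proposition~\ref{p:phase} with $\alpha^2=cN/D$. Then $\ln^2(2/\alpha)\lesssim D/N\le k_1/r$, while $A/r\le N/K$. It follows that
\begin{equation}\label{Edecay}
|E|\le e^{CA-N\eta/2}\qquad\text{in }\mathcal R .
\end{equation}
We now replace $\psi_-$ by
\[
\tilde\psi=\psi_--\gamma\,\frac{\psi_-(0,y)}{\psi_+(0,y)}\,\psi_+,\qquad \gamma=\frac{w_-(0,y,k)+ik}{w_+(0,y,k)+ik}.
\]
This solution satisfies the free condition $\tilde\psi_x+ik\tilde\psi=0$ at $(0,y)$. Set
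\[
h=-ig_\ell,\qquad \tilde h=-i\,\frac{\ell\psi_+\,\ell\tilde\psi}{W}=h(1-\gamma E).
\]
Both functions are analytic in $\mathcal R$, and continuous up to the real axis. Since $|w_++ik|\ge\Re k$, Lemma~\ref{l:direct}(a) and \eqref{Edecay} give
\begin{equation}\label{gE}
|\gamma E|\le m\,e^{CA-N\eta/2}.
\end{equation}
For real $k$ we have $T\tilde\psi=\overline{\psi_+}+\tilde R\psi_+$ for some $\tilde R$, and the condition at $(0,y)$ shows that $|\tilde R|=|s_+|<1$. As in \eqref{real}, we conclude that
\begin{equation}\label{htilde}
\Re\tilde h>0,\qquad |\arg\tilde h|\le\arcsin|s_+|\qquad\text{for }\eta=0 .
\end{equation}

\medskip
\textbf{B. Positivity.} For $\eta\lesssim A/N$ the bound \eqref{gE} allows $\gamma E$ to be exponentially large. We show that, in spite of this,
\begin{equation}\label{pos}
\Re\tilde h(z_0)>0\qquad\text{for }|\Re z_0-k_1|\le2r,\quad 0<\Im z_0\le2r .
\end{equation}
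The functions $\pi/2\pm\arg h$ are positive and harmonic in the first quadrant. On $[k_1/2,2k_1]$ they are at least $\arcsin|T|\ge e^{-CA}$. This interval has harmonic measure $\gtrsim1$ from any point of $\mathcal R$, so
\begin{equation}\label{angle}
\Re h\ge e^{-CA}|h|\qquad\text{in }\mathcal R .
\end{equation}
Consider the Gaussian
\[
\Phi(z)=\exp\Big(-\frac N{16r}(z-z_0)(z-\bar z_0)\Big).
\]
It satisfies $\Phi(z_0)=1$, and $0<\Phi\le1$ on the real line. We apply the minimum principle to $\Re\,[h(1-\Phi\gamma E)]$ in $\mathcal R$. On the bottom side this function equals $(1-\Phi)\Re h+\Phi\Re\tilde h>0$. By \eqref{gE},
\[
|\Phi\gamma E|\le\exp\Big(CA-\frac{N\eta}4-\frac N{16r}(k-\Re z_0)^2\Big),
\]
which is at most $e^{CA-Nr/4}$ on the other three sides. Since $Nr\ge KA$, \eqref{angle} gives positivity there as well. Evaluating at $z_0$ proves \eqref{pos}.

\medskip
\textbf{C. Conclusion.} By \eqref{pos}, the function $F=\log\tilde h-\log h$ is analytic in the smaller rectangle, with $|\Im F|<\pi$ and $e^F=1-\gamma E$. We claim that
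\begin{equation}\label{F}
|F(k+i\eta)|\lesssim m\Big(\frac A{N\eta}\Big)^4,\qquad k\in I,\quad 0<\eta\le r .
\end{equation}
If $m$ is smaller than a universal constant, then $A\le2$, and this is immediate from \eqref{gE}. Otherwise $m\approx1$. For a suitable $\eta_0\approx A/N$, which is less than $r$, \eqref{gE} gives $|F|\lesssim e^{-N\eta/4}$ when $\eta\ge\eta_0$. Since $\Im F$ is bounded we also have $|F'|\lesssim1/\eta$. Hence $|F|\lesssim\ln(2\eta_0/\eta)$ when $\eta\le\eta_0$. This proves \eqref{F}.

On the real line $\arg G_\ell=\arg\tilde h-\Im F$. By \eqref{htilde}, \eqref{F} and Lemma~\ref{l:stokes},
\[
\Big|\int\varphi\arg G_\ell\,dk\Big|\lesssim\Big(r^{\frac12}\|s_+\|_{L^2(I)}+rm\Big(\frac A{Nr}\Big)^4\Big)\|\varphi\|_5 .
\]
The proposition now follows from Lemma~\ref{l:tail}(b). \qed

\section{Localization of the eigenfunctions}\label{s:eig}

Next we prove Proposition~\ref{p:eig}. Again we take $N>0$. Let $A=A(\kappa)$, $D=D(\kappa)$, $y=N/2$ and $r=c\kappa N/D$. In the disc $|z-i\kappa|\le2r$ we have $\Im\theta\ge\frac34\kappa N$. Proposition~\ref{p:phase} with $\alpha^2=cN/D$, together with the hypothesis on $N$, gives
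\[
\ln|E(z)|\le-\tfrac12\kappa N+CB(z)
\]
in this disc.

We choose a circle which stays away from the singularities. Let $\nu$ range over those $\nu_i$ and $\kappa_i$ which exceed $\kappa/4$. There are $O(A)$ of them, so by averaging we find $r'\in[r,2r]$ with
\[
\sum_\nu\ln_+\frac{\kappa}{\big|r'-|\nu-\kappa|\big|}\lesssim A\ln\frac\kappa r\lesssim\frac{\kappa N}K .
\]
On the circle $|z-i\kappa|=r'$, this sum controls both $B(z)$ and $\ln(\kappa^2/\dist(z^2,\spec L))$, up to an additive constant. By Lemma~\ref{l:herg}, on this circle we have
\[
|G_\ell E|\lesssim M_\ell(\kappa)e^{-\kappa N/4}.
\]
The second identity in \eqref{S} and Lemma~\ref{l:tail}(a) show that $G_\ell(1-E)$ is analytic in the disc. Hence
\[
2\pi\sum_{|\kappa_i-\kappa|<r'}(\ell\phi_i)^2=\Big|\oint G_\ell\,dz\Big|=\Big|\oint G_\ell E\,dz\Big|\lesssim\kappa M_\ell(\kappa)e^{-\kappa N/4},
\]
as desired. \qed

\section{Pointwise estimates}\label{s:point}

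We now prove Proposition~\ref{p:point}, by adding up the contributions of all frequencies.

\medskip
\textbf{A. The frequency decomposition.} Let
\[
\rho(k)=k\quad\text{if }x\ge0,\qquad \rho(k)=\min\{k,\,|k-k_0|+\Delta\}\quad\text{if }x<0 .
\]
This function is $1$-Lipschitz. If $k_0\lesssim\sigma$ then $\Delta\gtrsim k_0$, and so $\rho(k)\approx k$ for all $k$. It follows that in every case $\rho(k)\approx k$ for $k\lesssim\sigma$.

We cover $[\sigma_0,\infty)$ by the middle halves of boundedly overlapping intervals $I$, with centers $k_I\ge\sigma_0$ and radii $r_I=c\rho(k_I)$. We take a partition of unity
\[
1=\chi(k/\sigma_0)+\sum_I\varphi_I(k),\qquad k\ge0 .
\]
Here $\chi$ is a fixed cutoff supported in $[-2,2]$, and $\varphi_I$ is supported in the middle half of $I$, with $\|\varphi_I\|_8\lesssim1$. For every $\ell$, the bound \eqref{small} holds in $I$ with the following value of $\delta=\delta_I$.

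\smallskip
(i) If $k_I\le4\sigma$, then $r_I\approx k_I$. We take $\delta_I=m(k_I)$, by \eqref{trivial}.

\smallskip
(ii) If $k_I>4\sigma$, $x<0$ and $k_0/2\le k_I\le2k_0$, we take
\[
\delta_I=m(k_0)\Delta^2/\rho(k_I)^2 .
\]
For $|k_I-k_0|\le\Delta$ this is \eqref{trivial}. Otherwise Proposition~\ref{p:cancel} applies with $|N|\approx tk_0\rho(k_I)$. Both of its terms are $O(mA/(|N|r_I))=O(\delta_I)$, since $\epsilon/k\lesssim m(k)A(k)$.

\smallskip
(iii) In all other cases $r_I\approx k_I$ and $|N|\approx D(k_I)$. Also $A(k_I)/(k_ID(k_I))\le\sigma/k_I$. By Proposition~\ref{p:cancel} we may take
\[
\delta_I=\frac\epsilon{k_I^2D(k_I)}+m(\sigma)\Big(\frac\sigma{k_I}\Big)^4 .
\]

In each case there are $O(1)$ intervals for each dyadic value of $\rho(k_I)$. We sum, using $\epsilon\lesssim\sigma^2D(\sigma)$ and $D(k)\approx t(\mu^2+k^2)$ for $k\ge\sigma$. This gives
\begin{equation}\label{sums}
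\sum_I\delta_I\lesssim1,\qquad \sum_I\Big(1+\frac{k_I}\mu\Big)k_Ir_I\delta_I\lesssim V_0+V_1\lesssim\mu^2 .
\end{equation}

\medskip
\textbf{B. The bound for $G$.} Call $z$ \emph{admissible} if
\[
0<\arg z\le\pi/4,\qquad |z|\gtrsim\sigma_0,\qquad \Im z\gtrsim\rho(|z|).
\]
The points $k_I+ir_I$ are admissible, and so are $\tau e^{i\pi/4}$ for $\tau\ge\sigma_0$. We claim that
\begin{equation}\label{G}
|G(z)|\lesssim1\qquad\text{for admissible }z .
\end{equation}
As a function of $\lambda=k^2$ in the upper half-plane, $\log G$ has bounded imaginary part and vanishes at infinity. It is therefore the Cauchy integral of the boundary values of $\arg G$, which are integrable. On the negative axis $\arg G=\arg g\ge0$. Since $\Re z^2\ge0$, that part of the integral has nonpositive real part, and so
\[
\ln|G(z)|\le\frac1\pi\Re\int_0^\infty\Big(\frac1{k-z}+\frac1{k+z}\Big)\arg G(k)\,dk .
\]
We insert the partition of unity. On $[0,2\sigma_0]$ we have $|k\pm z|\gtrsim\sigma_0$, so the first piece is $O(1)$. For all $k>0$ we have $\rho(k)\le\rho(|z|)+|k-z|\lesssim|k\pm z|$. Hence the kernel multiplied by $\varphi_I$ has norm $\|\cdot\|_5\lesssim r_I^{-1}$, and contributes $O(\delta_I)$. Now \eqref{G} follows from \eqref{sums}.

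\medskip
\textbf{C. The bound for $v$.} By Lemmas~\ref{l:herg} and \ref{l:exp} and by \eqref{G},
\[
\Big|\int_0^\infty\chi(k/\sigma_0)k\Im G\,dk\Big|\lesssim\sigma_0^2\le\sigma^2m(\sigma),\qquad
\Big|\int\varphi_Ik\Im G\,dk\Big|\lesssim k_Ir_I\delta_I .
\]
In view of \eqref{trace} and \eqref{sums}, this proves the bound for $v$ in \eqref{vV}.

\medskip
\textbf{D. The bound for $\us$.} We divide the eigenvalues into three groups.

Those with $\kappa_j\le C\sigma$ satisfy $\kappa_j\lesssim\sigma_0$. By Lemma~\ref{l:herg} and \eqref{G} they contribute $O(\sigma_0^2)$.

Those with $\kappa_j>C\sigma$ and $2t\kappa_j^2<x<8t\kappa_j^2$ satisfy $\kappa_j\approx k_0$. For the same reason they contribute $O(k_0^2)$. They exist only if $0<x<8\kappa_1^2t$ and $k_0\ge\sigma$.

The remaining ones exist only if $\sigma\lesssim\epsilon$. They satisfy
\[
\kappa_j|x-4t\kappa_j^2|\approx\kappa_jD(\kappa_j)\ge(\kappa_j/\sigma)A(\kappa_j).
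\]
If $C$ is large enough then Proposition~\ref{p:eig} applies. A dyadic block $\kappa_j\approx\tau$ has $O(A(\tau))$ elements, so it contributes $O(\tau^2e^{-c\tau/\sigma})$. The total is $O(\sigma^2)=O(\sigma^2m(\sigma))$. This proves the bound for $\us$ in \eqref{sV}.

\medskip
\textbf{E. The derivatives.} So far we know that $|u|\lesssim\mu^2$ at every point. We first check that our parameters vary slowly, namely that $\sigma$, $\mu$ and $\rho(\cdot)$ at $x'$ are comparable to their values at $x$ whenever $|x'-x|\le1/(4\mu)$.

The frequency $\sigma$ is largest at $x=0$. Hence $d(x)=D(\sigma)=A(\sigma)/\sigma$ satisfies
\[
\max\{|x|,d(0)\}\le d(x)\le|x|+d(0).
\]
Since $1/\mu\le d(x)$, we get $d(x')\approx d(x)$, and the assertion follows for $\sigma$ and $\mu$. If $k_0\le\sigma$ at $x$, then $k_0\lesssim\sigma$ at $x'$, and $\rho(k)\approx k$ at both points. Otherwise $|x|\ge d(x)/2$, so $x'/x\approx1$ and the two values of $\Delta$ are comparable. Moreover $k_0$ changes by $O(1/(tk_0^2))=O(\Delta^2/k_0)=O(\Delta)$. This proves the assertion for $\rho$.

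Now let $z$ be admissible, $\beta=\mu+|z|$ and $J=[x,x+1/(4\beta)]$. Throughout $J$ we have $|u-z^2|\lesssim\beta^2$ and $|G(z)|\lesssim1$. The first of these bounds implies that
\[
\prod_\pm\big(|\psi_\pm(x)|+\beta^{-1}|\psi_{\pm,x}(x)|\big)\lesssim\sup_J|\psi_+\psi_-| .
\]
Indeed, after rescaling to $\beta=1$ and normalizing the Cauchy data, this follows from weak-$*$ compactness of the potentials, because a product of two nontrivial solutions cannot vanish on an interval. Consequently the functionals $\ell_\pm\psi=\psi(t,x)\pm\beta^{-1}\psi_x(t,x)$ satisfy $|G_{\ell_\pm}(z)|\lesssim1$. They also recover the derivatives:
\[
G_x=\frac\beta2\,(G_{\ell_+}-G_{\ell_-}),\qquad (\phi_j^2)_x=\frac\beta2\big((\ell_+\phi_j)^2-(\ell_-\phi_j)^2\big).
\]

Each term in steps C and D was estimated by using \eqref{G} at a single admissible point $z$, together with bounds which hold for every $\ell$. We repeat that estimate with the functionals $\ell_\pm$ associated to $z$. The derivative of the term then obeys the same bound, multiplied by $\mu+|z|$. Summing as before, with the help of \eqref{sums}, completes the proof of \eqref{vV} and \eqref{sV}. \qed

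\section{Soliton resolution and optimality}\label{s:res}

In this section $u_0$ is any datum with $\|u_0\|_Y\le\epsilon$.

\begin{proof}[Proof of Theorem~\ref{t:res}]
Consider first Schwartz data. Lemmas~\ref{l:herg} and \ref{l:direct}(c) and Proposition~\ref{p:point} give
\begin{equation}\label{sumphi}
\sum_j\phi_j^2\lesssim\epsilon,\qquad j\lesssim A(\kappa_j).
\end{equation}
With $N=x-4\kappa_j^2t$, we also have
\begin{equation}\label{loc}
\phi_j^2\lesssim\kappa_je^{-\kappa_j|N|/4}\qquad\text{if }\ \kappa_j|N|>CA(\kappa_j)\ln^2(2+\kappa_j^3t).
\end{equation}
Indeed, this condition implies $D(\kappa_j)/|N|\le1+16\kappa_j^3t$, so Proposition~\ref{p:eig} applies. It also implies $\kappa_j\ge\sigma$, so $M(\kappa_j)\lesssim1$. By \eqref{fL}, both \eqref{sumphi} and \eqref{loc} extend to general data. In particular $\sum\kappa_j^2<\infty$, and the series for $\us$ converges uniformly in $(t,x)$. Since $v\to0$ uniformly, it suffices to find the asymptotic shape of each $\phi_j$.

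Fix $j$, write $\kappa=\kappa_j$, and let $x_j(t)$ be a maximum point of $|\phi_j(t)|$. We choose the sign so that $\phi_j>0$ there. Since $\|\phi_j\|_{L^2}=1$, \eqref{loc} shows that $\phi_j(t,x_j)^2\gtrsim_{j,u_0}\ln^{-2}t$ for large $t$, and then that $x_j=4\kappa^2t+O_{j,u_0}(\ln^2t)$. At bounded distance from $x_j$, each of the other eigenfunctions tends to zero, again by \eqref{loc}. So in this region $u=-4\kappa\phi_j^2+o(1)$, and
\[
\phi_{j,xx}=(\kappa^2-4\kappa\phi_j^2+o(1))\phi_j .
\]
At the maximum point this gives $4\phi_j^2\ge\kappa-o(1)$.

The functions $\phi_j(t,x_j(t)+\cdot)$, $t\geq 1$, are bounded in $C^2$. Any $C^1_{loc}$ limit point $\phi$ as $t\to\infty$ is an $L^2$ solution of
\[
\phi''=\kappa^2\phi-4\kappa\phi^3,\qquad \phi(0)>0,\qquad \phi'(0)=0 .
\]
Hence $\phi=(\kappa/2)^{1/2}\sech(\kappa x)$. This function has $L^2$ norm one. So the convergence is strong in $L^2$, and by interpolation it is uniform. As $4\kappa\phi^2=2\kappa^2\sech^2(\kappa x)$, the theorem follows.
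\end{proof}

We end with the optimality statements made in the introduction.

\begin{proposition}
a) If $\kappa_1>0$ then $\|u(t)\|_{L^\infty}\ge\kappa_1^2$ for all $t>0$, so $u$ cannot satisfy \eqref{airy} globally. If $u$ satisfies \eqref{ell} at time $t$ with constant $C_0\ge1$, then
\[
t\lesssim C_0^2\,\epsilon\kappa_1^{-4}\ln^2(2+\epsilon^3t).
\]

b) If $u_0\ge0$ is a nonzero Schwartz function, then $v=u$ and $\liminf_{t\to\infty}t^{1/2}\|v(t)\|_{L^\infty}>0$.
\end{proposition}

\begin{proof}
a) The first claim holds because $L(t)\ge\inf u(t)$. For the second, we use Theorem~\ref{t:main}(b) when $x\le8(\epsilon t)^{1/2}$, and \eqref{ell} for larger $x$. This gives
\[
\kappa_1^2\le\|u(t)\|_{L^\infty}\lesssim C_0(\epsilon/t)^{\frac12}\ln(2+\epsilon^3t).
\]

b) Here $L\ge0$, so $\us=0$. With $\omega=(1+x^2)^{1/2}$ we have
\[
\frac d{dt}\int\omega u^2\,dx=\int\omega'''u^2-3\omega'u_x^2-4\omega'u^3\,dx .
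\]
The right side is bounded in time, by the conservation of mass and energy. So for $t\ge1$, at least half of the conserved mass $\int u^2dx$ lies in a region $|x|\lesssim_{u_0}t$. The lower bound follows.
\end{proof}

\end{document}
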